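\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\CP}{{\mathbf{CP}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\const}{\operatorname{const}}

\begin{document}
\title{On outer billiards integrable near the table}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an oval whose outer billiard map has a smooth non-degenerate first integral near the oval is real analytic. It is an ellipse unless its complexified affine curvature has a natural boundary and grows there at most polynomially, but faster than the inverse square of the distance. Neither the oval nor the integral is assumed algebraic.
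\end{abstract}

By an oval we mean a closed convex $C^\infty$ plane curve $C$ of positive curvature. Parameterize it by affine arc length: $[\gamma'(s),\gamma''(s)]=1$, where the bracket is the determinant. Every point outside $C$ is uniquely written as $\gamma(s)-\lambda\gamma'(s)$ with $\lambda>0$, and the outer billiard map $T$ takes it to $\gamma(s)+\lambda\gamma'(s)$. As in \cite{GS}, call $T$ {\it integrable near $C$} if it preserves a smooth function that is defined in a closed outer neighborhood of $C$ and has no critical points on $C$.

Ellipses have this property, and Tabachnikov \cite{Ta} conjectured that no other ovals do. He proved this for polynomial integrals under non-degeneracy assumptions. Glutsyuk and Shustin \cite{GS} removed these assumptions, and Glutsyuk \cite{Gl} treated rational integrals. Bialy \cite{Bi} proved that $C$ is an ellipse if its whole exterior is foliated by invariant curves. A proof of the corresponding conjecture for inner billiards is given in the recent preprints \cite{O1,O2}.

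We allow an arbitrary smooth integral in an arbitrarily thin neighborhood. Rescale the plane so that $\gamma$ has period $2\pi$. The affine curvature $k$ is defined by $\gamma'''=-k\gamma'$; it is constant only for ellipses. If $C$ is analytic, let
$$
X=\{s\in\C:\ |\im s|<H\},\qquad 0<H\le\infty,
$$
be the widest strip in which $k$ is holomorphic. For finite $H$, put $\delta(s)=H-|\im s|$.

\begin{theorem} \label{main}
If $T$ is integrable near $C$, then $C$ is real analytic. Moreover, $C$ is an ellipse in each of the following cases:\\
1). $H=\infty$, or $k$ continues analytically across at least one point of $\partial X$;\\
2). $H<\infty$ and $k=O(\delta^{-2})$;\\
3). $H<\infty$ and $k$ is not $O(\delta^{-A})$ for any $A$.
\end{theorem}

Case 1 contains all algebraic ovals, however singular their complexifications, and hence all ovals with a polynomial or rational integral. Indeed, $ds^3$ is then a meromorphic cubic differential on a compact Riemann surface, so $k$ continues along all but countably many vertical rays. Case 2 allows natural boundaries. Since $2k$ is the Schwarzian derivative of the slope of $\gamma'$, it occurs whenever this slope is univalent in all hyperbolic discs of some fixed radius in $X$. The theorem falls short of the full conjecture; see the Remarks.

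The plan is borrowed from the outline in the introduction of \cite{O2}: construct an analytic conjugacy, recover a finite orbit from the jets of its ends, conclude that a local continuation of the conjugacy is a global one, and exclude the places where the rescaled curvature is small. No result of \cite{O1,O2} is used. Our treatment of the natural boundary, Lemma \ref{step}, differs from the Brownian motion argument described there.

\paragraph{Proof.} We shall often use the following form of Hartogs' theorem.

\begin{lemma} \label{hartogs}
Let $f(\zeta,t)$ be holomorphic near $\{0\}\times V$, where $V\subset\C$ is a domain. Suppose that each $f(\cdot,t)$ extends to the disc $|\zeta|<\rho(t)$ with $|f|\le1$. If a continuous function $v$ lies below all superharmonic majorants of $\log\rho$, then $f$ extends to $\{|\zeta|<e^{v(t)}\}$ with $|f|\le1$.
\end{lemma}

Indeed, if $f=\sum f_m(t)\zeta^m$, then $-\frac1m\log|f_m|$ is such a majorant; the bound follows by applying this to the powers of $f$. The centers of the discs may depend holomorphically on $t$. We shrink the discs slightly when this is needed for boundedness. By Vitali's theorem, the lemma also propagates the convergence of sequences of functions.

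Define $S(s,\lambda)=(s_1,\lambda_1)$ by $\gamma(s)+\lambda\gamma'(s)=\gamma(s_1)-\lambda_1\gamma'(s_1)$. This is $T$ in other coordinates. Near $\lambda=0$ it is a smooth map, determined by $k$, and
\begin{equation} \label{S}
S(s,\lambda)=\bigl(s+2\lambda+O(\lambda^3),\ \lambda+\tfrac2{15}k'(s)\lambda^4+O(\lambda^5)\bigr).
\end{equation}
It preserves the area form $\lambda\,d\lambda\wedge ds$, and $\lambda\mapsto-\lambda$ conjugates it to its inverse. Put $\sigma(\theta,t)=(\theta+2t,t)$ and $\eta=\im t$.

\begin{lemma} \label{conj}
The oval is analytic. Near $(\R/2\pi\Z)\times\{0\}$ there is an analytic map $\Psi(\theta,t)=(u,\lambda)$ with $S\Psi=\Psi\sigma$. Here $u=\theta+O(t^2)$ is even in $t$, $\lambda=t+O(t^3)$ is odd, and
\begin{equation} \label{area}
\lambda\,d\lambda\wedge du=J(t)\,dt\wedge d\theta,\qquad J(t)=t+O(t^3).
\end{equation}
\end{lemma}

\paragraph{Proof of Lemma \ref{conj}.} The value of the integral at $\gamma(s)+\lambda\gamma'(s)$ is even in $\lambda$ and $S$-invariant. By (\ref{S}), it equals $c_0+c_1\lambda^2+O(\lambda^4)$ with constants $c_0$ and $c_1\ne0$. The usual construction of angle variables gives a smooth $\Psi$ with all the stated properties. Normalize $u-\theta$ to have zero mean for each $t$.

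To see that $C$ is analytic, we glue a complex surface, in the spirit of \cite{BG,LM}. Extend $\gamma,\gamma',u,\lambda$ to complex arguments, compatibly with conjugation, so that their $\bar\partial$-derivatives are flat at real points. Put $P_\pm=\gamma(u)\pm\lambda\gamma'(u)$. The difference $P_+-P_-\circ\sigma$ is flat along the real annulus. For small $t$, the hypersurface $N=\{\im u=0\}$ is a graph lying in $|\im\theta|\le|\eta|/4$. Let $\Pi$ be the region between $N$ and $\sigma N$, with $\eta\neq0$. Using a cutoff in $\im\theta/\eta$, define $P:\Pi\to\C^2$ that equals $P_+$ near $N$ and $P_-\circ\sigma$ near $\sigma N$.

The complex Jacobian of $P$ is comparable to $|t|\ge|\eta|$, while $\bar\partial P=O(\eta^\infty)$ with all derivatives. So $P$ induces a complex structure on $\Pi$ that differs from the standard one by $O(\eta^\infty)$. Along $N$, the structures induced by $P_+$ and $P_-$ agree to infinite order, since both agree with the one induced by $\Psi$. Hence the $\sigma$-translates of our structure fit together smoothly. Only $O(1/|\eta|)$ translates meet $|\im\theta|<1$, so the result extends smoothly across $\eta=0$.

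By the Newlander--Nirenberg theorem we obtain a complex surface, on which $\sigma$ is holomorphic and conjugation is antiholomorphic. The real annulus acquires an analytic structure. The map $P$ is holomorphic in two opposite wedges with this edge, so $P_+$ is analytic on the annulus by the edge-of-the-wedge theorem. Then $\gamma(u)=(P_++P_+\circ\sigma^{-1})/2$ is an analytic map of rank one, and $C$ is analytic.

Return to the standard structure; $S$ is now analytic. Fix a large $m$ and a small non-real $t$. Truncate the Fourier series of $\Psi$ at order $1/|\eta|$, and its Taylor series at $\re t$ at order $m$. This gives holomorphic coordinates in which $S=\sigma+(e_1,e_2)$, with $e_i=O(\eta^m)$ in the $5|\eta|$-neighborhood of $\R\times\{\re t\}$. We seek a curve $(\theta+\phi(\theta),t+\psi(\theta))$, where $\phi$ has zero mean, such that
$$
\phi(\theta+2t)-\phi(\theta)=2\psi+e_1,\qquad \psi(\theta+2t)-\psi(\theta)=e_2-\beta.
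$$
Here $e_i$ are evaluated on the curve and $\beta$ is the mean of $e_2$. Since $|e^{2int}-1|\ge|\eta|$ for $n\ne0$, this is a contraction problem in the algebra of absolutely convergent Fourier series on $|\im\theta|\le|\eta|$. The map $S$ preserves $\oint\lambda^2ds$, whereas a shift of the second coordinate by $\beta$ changes it by $4\pi t\beta(1+o(1))$. So $\beta=0$.

Normalize these invariant curves as $\Psi$ was normalized. By local uniqueness they depend holomorphically on $t$, and they tend to $\Psi$ as $\eta\to0$. The edge-of-the-wedge theorem shows that $\Psi$ is analytic.
\proofend

Thus there is an analytic map $\Gamma(\theta,t)$ to the plane, even in $t$, with
\begin{equation} \label{Gamma}
\Gamma(\theta\pm t,t)=M\pm D,\qquad M=\gamma(u),\quad D=\lambda\gamma'(u).
\end{equation}
In particular $\Gamma(\theta,0)=\gamma(\theta)$. The idea is to continue $\Gamma$ in the imaginary direction of $\theta$. The next three lemmas show that it suffices to do so along one vertical segment.

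Put $\Gamma_j=\Gamma\circ\sigma^j$. Let $L$ be the field generated over $\C(t)$ by the coordinates of all $\Gamma_j$ and their partial derivatives. Let $L_{a,b}$ be generated in the same way by $\Gamma_a$ and $\Gamma_b$ alone.

\begin{lemma} \label{ends}
For $a<j<b$, the coordinates of $\Gamma_j$ are algebraic over $L_{a,b}$.
\end{lemma}

\paragraph{Proof of Lemma \ref{ends}.} We may take $a=0$, $b=n$. An $r$-chain consists of a point $P_0$ and $r$-jets of curves at points $M_1,\dots,M_n$, such that the $j$th tangent line passes through $P_{j-1}$, where $P_j=2M_j-P_{j-1}$. Assign to it the $(r-1)$-jet at $P_0$ of the composition of the $n$ outer billiard maps. This is a rational map $\Phi_r$, equivariant under affine transformations.

Consider the chain with $P_0=(0,-1)$ whose curves are the parabola $y=x^2$ at $x=1,3,\dots,2n-1$. We claim that, for large $r$, it is isolated in its fiber.

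Let $Z_r$ be the germ of this fiber. If the coefficient of order $r+1$ of the $j$th curve changes by $c_j$, the $r$-jet of the composition changes by $\sum c_jv_j(d\xi_j)^r$. Here $v_j$ are non-zero vectors and $\xi_j$ is the abscissa of the $j$th tangency point. The forms $d\xi_j$ are pairwise non-proportional, so their $r$th powers are independent for $r>n$. For such $r$, the projection $Z_{r+1}\to Z_r$ is a closed embedding, and the germs stabilize.

If the claim fails, an arc in the stable germ gives formal curves
$$
y=x^2-f_j(x),\qquad f_j=\sum_{m\ge1}\eps^mf_{jm}(x),\quad f_{jm}\in\C[[x-2j+1]],
$$
not all equal to the parabola, with composition independent of $\eps$. In the coordinates $(x,t)$, where $y=x^2-t^2$, the reflection in such a curve is
$$
x\mapsto x+2l,\quad t^2\mapsto t^2+2lf'(x+l),\qquad l^2=t^2-f(x+l)+lf'(x+l).
$$
The coefficient of $\eps^m$ in the final value of $t^2$ vanishes. If $f_{jm'}$ are polynomials for $m'<m$, this gives
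$$
\sum_j f'_{jm}(x+(2j-1)t)\in\C[x,t,t^{-1}].
$$
Following Abel, apply $\prod_{i\ne j}(\partial_t-(2i-1)\partial_x)$ and put $t=1$. It follows that $f_{jm}$ is a polynomial too.

Write $f_j=\eps^q\phi_j+\dots$, with not all $\phi_j$ zero. Substitute $\eps^q=wt^2$ in the identity $\sum l_j=nt$, divide by $t$, and let $t\to0$ in each coefficient. We get $\sum\sqrt{1-w\phi_j(x)}=n$. All power sums of the $\phi_j$ vanish, so $\phi_j=0$. This proves the claim.

As $t\to0$, the chain of the orbit $\Gamma_0,\dots,\Gamma_n$ tends, after affine normalization, to the chain of the parabola. By semicontinuity of fiber dimension, it is isolated in its fiber for small $t\neq0$. Hence $\Phi_r$ is generically finite on the Zariski closure of these chains. Its components belong to $L_{0,n}$, and the lemma follows.
\proofend

\begin{lemma} \label{galois}
A differential automorphism $g$ of the algebraic closure $\bar L$ over $\C(t)$ that fixes all but finitely many $\Gamma_j$ fixes them all.
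\end{lemma}

\paragraph{Proof of Lemma \ref{galois}.} Otherwise, after a shift, $g$ fixes $\Gamma_j$ for $j\le0$ and $j\ge m$, and moves $\Gamma_1$. Realize $\bar L$ by Puiseux series in $t$ with coefficients algebraic over the meromorphic functions of $\theta$. The automorphism $\iota:t^\alpha\mapsto e^{i\pi\alpha}t^\alpha$ interchanges $\Gamma_j$ and $\Gamma_{-j}$. We claim that it fixes $g\Gamma_1$.

Write $\Gamma_0=(x,y)$ and $g\Gamma_1-\Gamma_0=2l(1,p)$. Interchanging the axes if needed, assume that $p$ has no negative powers of $t$. The identity $[dM,D]=0$ gives $dy-p\,dx+l\,dp=0$. So $p$ determines $l$, and
$$
(y_\theta-px_\theta)p_t=(y_t-px_t)p_\theta.
$$
Suppose that $y_\theta-px_\theta\ne0$ at $t=0$. The first term $t^\alpha$ of $p$ with $\alpha\notin2\Z$ would produce an uncancelled term $t^{\alpha-1}$. So $p$ is even, as needed.

In the other case $p$ is the slope of $\gamma$ at some $s=\theta+o(1)$. Let $f$ be the difference between $y-px$ and the intercept of the tangent line at $s$. Then $f=o(1)$ and $df\wedge ds=0$, and the lowest term in $t$ shows that $f=0$. Thus this tangent line passes through $\Gamma_0$. There are only two such values $s=\theta+o(1)$, so $g\Gamma_1=\Gamma_{\pm1}$. Both are impossible, since $g$ moves $\Gamma_1$ and fixes $\Gamma_{-1}$.

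The commutator $\iota^{-1}g^{-1}\iota g$ therefore takes $\Gamma_1$ to $\Gamma_{-1}$, and fixes $t$ and all $\Gamma_j$ with $|j|\ge m$. Its shifts $\chi_i$ take $\Gamma_{i+1}$ to $\Gamma_{i-1}$ and fix $\Gamma_j$ for $|j-i|\ge m$. Applying $\chi_{b+1}$ and $\chi_{-b-1}^{-1}$, we see that, for large $b$, the point $\Gamma_1$ has the same degree over $L_{-b-2,b+2}$ as over $L_{-b,b}$. By Lemma \ref{ends}, these degrees are finite, hence bounded. But the points $\Gamma_j$ with odd $j\in[1,b-m]$ are distinct and conjugate over $L_{-b,b}$, a contradiction.
\proofend

\begin{lemma} \label{column}
Let $t_0$ be small and real, with $t_0/\pi$ irrational. If $\Gamma$ continues holomorphically to a neighborhood of a vertical segment $[x_0,x_0+ih]\times\{t_0\}$, $x_0\in\R$, then it continues meromorphically to a neighborhood of $\{0\le\im\theta\le h\}\times\{t_0\}$.
\end{lemma}

\paragraph{Proof of Lemma \ref{column}.} For real $x$, let $K_x$ be the field of meromorphic germs along $[x,x+ih]\times\{t_0\}$. It contains $\Gamma_j$ whenever $x+2jt_0$ is close to $x_0$ modulo $2\pi$, which happens for arbitrarily large $j$ of both signs. By Lemma \ref{ends}, all $\Gamma_j$ are algebraic over $K_x$.

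Cover the cylinder by finitely many vertical boxes, in each of which $\Gamma$ satisfies algebraic equations. Their branch curves, other than $t=t_0$, meet $t=t_0$ in finitely many points. By irrationality, a given germ of a curve along our segment, other than $t=t_0$, is a branch curve of only finitely many $\Gamma_j$. Every element of its inertia groups in $\mathrm{Gal}(\bar K_x/K_x)$ thus restricts to an automorphism as in Lemma \ref{galois}, and fixes $\Gamma$.

So no sheet of $\Gamma$ ramifies off $t=t_0$. A loop around this line can be taken at $\theta=x$, where our branch is single-valued. Hence the coordinates of $\Gamma$ lie in $K_x$.
\proofend

From now on, assume that $k$ is not constant. We must reach a contradiction in each of the three cases.

\begin{lemma} \label{local}
Let $k$ be holomorphic near $s_0$. If $\Psi$ continues to $(\theta,0)$ for all $\theta$ near $s_0$ with $\im\theta<\im s_0$, then it continues to $(s_0,0)$.
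\end{lemma}

\paragraph{Proof of Lemma \ref{local}.} Fix a small $\rho$, then take $\eps\ll\rho$, and then a sufficiently small $r$. For $|t|\le r$, the map $\Psi$ is holomorphic in the $\eps$-disc about $s_0-2i\eps$. If $|\eta|\ge r/2$, the formula $\Psi\sigma^j=S^j\Psi$ continues it to the concentric $\rho$-disc. This takes $O(1/r)$ iterations, which stay near a straight segment by (\ref{S}). At $t=0$, Lemma \ref{hartogs} gives the radius $\eps^{1/3}\rho^{2/3}>2\eps$.
\proofend

For $0\le h<H$, let $R(h)$ be the supremum of $r\le1$ such that, for $|\im\theta|\le h$ and $|t|\le r$, the map $\Psi$ is holomorphic and $|u_\theta-1|,|\lambda/t-1|\le1$. By Lemma \ref{local}, $R(h)>0$. By (\ref{S}), the coefficient of $t^3$ in $\lambda$ is $k/15+\const$. For $|\im\theta|\le h$ and $|t|<R(h)$, the Schwarz lemma gives
\begin{equation} \label{bounds}
\Bigl|\frac\lambda t-1\Bigr|\le\frac{|t|^2}{R(h)^2},\quad
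|u-\theta|\le|t|^2\Bigl(\const+\int_0^hR^{-2}\Bigr),\quad
|k|\le\frac{\const}{R(h)^2}.
\end{equation}

We shall rescale as follows:
$$
\theta=\theta_n+\ell_n\zeta,\quad t=r_n\tau,\quad U_n=\frac{u-\theta_n}{\ell_n},\quad \Lambda_n=\frac\lambda{r_n},\quad \kappa_n(\zeta)=r_n^2k(\theta).
$$
Suppose that $r_n/\ell_n\to0$ and $\kappa_n\to\kappa$. For constant $k$, the map $S$ fixes $\lambda$ and adds $2k^{-1/2}\arctan(\lambda\sqrt k)$ to $s$. By the implicit function theorem, the rescaled $S$ equals $\mathrm{id}+(r_n/\ell_n)(Y+o(1))$, where $Y$ is a holomorphic vector field with $U$-component $2\kappa(U)^{-1/2}\arctan(\Lambda\sqrt{\kappa(U)})$. This holds for every branch of the arctangent. The field preserves $\Lambda\,d\Lambda\wedge dU$, so it has the first integral $\Lambda^3B(p)$, where $p=-\kappa(U)\Lambda^2$ and
\begin{equation} \label{B}
B(p)=\frac3{2p}\Bigl(1-\frac{1-p}{\sqrt p}\operatorname{artanh}\sqrt p\Bigr)=\sum_{j\ge0}\frac{3p^j}{(2j+1)(2j+3)}.
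\end{equation}
Every limit of $(U_n,\Lambda_n)$ solves $2\tau\,\partial_\zeta(U,\Lambda)=Y$. The convergence of Euler polygons yields the following principle.

\medskip\noindent
$(*)$ {\it If $(U_n,\Lambda_n)$ converge near $(\zeta,\tau)$, and the limit continues as a regular solution along a segment parallel to $\tau$, then $(U_n,\Lambda_n)$ continue and converge along this segment.}

\begin{lemma} \label{radius}
If $H<\infty$ and $k=O(\delta^{-2})$, then $R(H-y)/y$ is bounded away from zero.
\end{lemma}

\paragraph{Proof of Lemma \ref{radius}.} Otherwise choose $\ell_n\to0$ and $r_n=R(H-\ell_n)$ so that $r_n/\ell_n\to0$ and $R(H-y)/y\ge r_n/2\ell_n$ for $y\ge\ell_n$. Take any $\theta_n$ with $\im\theta_n=H$. Then $\kappa=0$ in the lower half-plane. By (\ref{bounds}), the maps $(U_n,\Lambda_n)$ form a normal family for $|\tau|\le3$ and $\im\zeta<-7$, and every limit is asymptotic to $(\zeta,\tau)$ as $\im\zeta\to-\infty$. So it equals $(\zeta,\tau)$.

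By $(*)$, the convergence extends to $\im\zeta<0$ for non-real $\tau$, and by Lemma \ref{hartogs} for real $\tau$ as well. Since $\re\theta_n$ is arbitrary, $R(H-\ell_n)\ge2r_n$ for large $n$, a contradiction.
\proofend

\begin{lemma} \label{growth}
One has $H<\infty$ and $k=O(\delta^{-A})$ for some $A$.
\end{lemma}

\paragraph{Proof of Lemma \ref{growth}.} Suppose not. For each $n$ we choose $h_n<h_n'<H$, with $h_n\ge h_n'/2$, so that $h_n$ maximizes $(h_n'-h)^n/R(h)$ on $[0,h_n']$ up to a factor 2, and so that $R(h_n)$ and $R(h_n)/(h_n'-h_n)$ are less than $n^{-2}$. If $H<\infty$, it suffices by (\ref{bounds}) to take $h_n'$ close to $H$. If $H=\infty$, then $1/R$ grows at least exponentially, so there are arbitrarily large $h'$ with $R(h'/2)\ge4(h')^nR(h'-1)$; take one of them.

Put $\ell_n=(h_n'-h_n)/n$ and $\im\theta_n=h_n$, and take $r_n\sim R(h_n)$ with $r_n/\pi$ irrational. Then
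$$
R(h_n+\ell_ny)\ge\tfrac13\,r_n(1-y/n)^n.
$$
By (\ref{bounds}), along a subsequence $\kappa_n$ tends to an entire function that is $O(e^{2\im\zeta})$, that is, to $ce^{-2i\zeta}$. The maps $(U_n,\Lambda_n)$ converge where $|\tau|e^{\im\zeta}$ is small, and the limit is asymptotic to $(\zeta,\tau)$ as $\im\zeta\to-\infty$. If $c=0$ for every choice of $\re\theta_n$, we get a contradiction as in Lemma \ref{radius}. So assume $c\ne0$.

On the limit solution $\Lambda^3B(p)=\tau^3$. Using $(p^{3/2}B)'=\frac32\operatorname{artanh}\sqrt p$, we find that $p$ is a function of $q=-c\tau^2e^{-2i\zeta}$, with
\begin{equation} \label{ode}
q\,\frac{dp}{dq}=p\,B(p)^{2/3},\qquad p=q+\tfrac2{15}q^2+\dots
\end{equation}
The coefficients of $B$ are log-convex, so those of $1-1/B$ are non-negative by Kaluza's theorem \cite{Ka}. The same then holds for $B^{2/3}$ and for $p(q)$. Hence there is $q_*>0$ with $p(q_*)=1$ and $|p|<1$ at all other points of $|q|\le q_*$. At those points the solution is regular, because $|B-1|\le1/2$ in the unit disc.

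For $\tau$ near 1, introduce $\xi=\zeta+i\log\tau+\const$ by $q=q_*e^{-2i\xi}$. By $(*)$ and Lemma \ref{hartogs}, we have convergence for $\im\xi<0$. Near a small real $\xi_1\ne0$, the principle $(*)$ extends it to $\im\xi<\eps|\im\tau|$ for some $\eps>0$. Lemma \ref{hartogs} then extends it to a full neighborhood of $(\xi_1,1)$. By Lemma \ref{column}, for all large $n$, the map $\Gamma(\cdot,r_n)$ is meromorphic up to a fixed positive value of $\im\xi$.

On every sheet, $B\to3/2$ as $p\to1$. So the solution of (\ref{ode}) continues around $\xi=0$, with $p-1\sim\const\cdot\xi$. By $(*)$, the convergence extends along a horizontal segment passing just above $0$, from near $-\xi_1$ to near $\xi_1$. Thus it holds along a small loop around $0$.

The function $k(u)\lambda^2$ is rational in $M$, $D$ and their $\theta$-derivatives, since $\lambda/u_\theta$, $u_\theta^3$ and $k(u)u_\theta^2$ are. So it is single-valued along the loop, and so is its limit $-p$. By (\ref{ode}), the same is true of $B(p)$. But $p$ goes around 1, and (\ref{B}) then changes by a non-zero multiple of $(1-p)p^{-3/2}$. This is a contradiction.
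\proofend

\begin{lemma} \label{natural}
Every point of $\partial X$ is singular for $k$.
\end{lemma}

\paragraph{Proof of Lemma \ref{natural}.} Otherwise, by symmetry and Lemma \ref{local}, $\Gamma$ continues along a vertical segment of height $h>H$ for all small $t$. Let $a^*(t)$ be the supremum of heights $h'$ such that $\Gamma$ is meromorphic near $\{0\le\im\theta\le h'\}\times\{t\}$. By Levi's theorem on the radius of meromorphy \cite{Siu}, $a^*$ is superharmonic or infinite. By Lemma \ref{column}, $a^*\ge h$ on a real interval about $0$ less a countable set. Such a set is not thin at $0$, see \cite{Ra}. So $a^*(0)\ge h$.

Thus $\gamma$ is meromorphic on $\im s=H$, and it has a pole $s_0$ there by the maximality of $H$. The poles of $k$ are at most double, so Lemma \ref{radius} applies. Choose affine coordinates $x,y$ whose orders on $\gamma$ at $s_0$ are distinct and non-zero. Since $[\gamma',\gamma'']=1$, these orders are $-m$ and $m+3$, with $m\ge1$.

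Rescale with $\theta_n=s_0$ and $\ell_n=r_n\to0$. By (\ref{bounds}), a subsequence of $(U_n,\Lambda_n)$ converges near $(-i,0)$. The function $\mu=\Lambda/U$ is a non-zero limit of dilations of the meromorphic germ $-D_x/(mM_x)$, where the subscript denotes the coordinate. Hence $\mu$ is a rational function of $z=\zeta/\tau$. It vanishes at infinity, so it has a finite pole.

Evaluate $x^{m+3}y^m$ at $\Gamma$ in the two ways given by (\ref{Gamma}). In the limit,
$$
Q(\mu(z-1))=Q(-\mu(z+1)),\qquad Q(\mu)=(1-m\mu)^{m+3}(1+(m+3)\mu)^m.
$$
So the poles of $\mu$ are invariant under $z\mapsto z+2$, which is absurd.
\proofend

This settles cases 1 and 3. It remains to consider a natural boundary with $k=O(\delta^{-2})$.

Replace $\delta$ by the comparable smooth function $\cos(\pi\im s/2H)$, and define affine charts
$$
A_s(v_1,v_2)=\gamma(s)+v_1\delta(s)\gamma'(s)+v_2\delta(s)^2\gamma''(s).
$$
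By the equation $\gamma'''=-k\gamma'$, the form $A_s^{-1}dA_s$ and its derivatives are bounded in the hyperbolic metric of $X$. In particular, $A_s^{\pm1}$ grow at most like a power of $1/\delta$. The normalized curves $w\mapsto A_s^{-1}\gamma(s+\delta(s)w)$ form a normal family. Call their limits, defined on strips or half-planes, {\it limit curves}. This class is closed under further normalization and passage to the limit.

\begin{lemma} \label{quiet}
The affine curvature of a limit curve does not continue across any finite boundary point.
\end{lemma}

\paragraph{Proof of Lemma \ref{quiet}.} Otherwise a further normalization gives $\theta_n$ with $\im\theta_n=H$, and $\ell_n=r_n\to0$, such that $\kappa_n\to0$ in the lower half-plane. The rescaled $S$ tends to $(U,\Lambda)\mapsto(U+2\Lambda,\Lambda)$. By Lemma \ref{radius} and (\ref{bounds}), $(U_n,\Lambda_n)\to(\zeta,\tau)$ for $|\tau|\le2$ and $\im\zeta\ll0$. By iteration, this holds in the whole lower half-plane if $\tau$ is not real.

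By (\ref{Gamma}), for these $\tau$ and large $n$, the map $\Gamma$ continues to any given compact part of $\im\zeta<|\im\tau|$. Apply Lemma \ref{hartogs} with center $-i\rho$, where $\rho$ is large. The mean of $\log(\rho+|\im\tau|)$ over $|\tau|=1$ exceeds $\log\rho$. So $\gamma=\Gamma(\cdot,0)$ continues across $\partial X$, contrary to Lemma \ref{natural}.
\proofend

\begin{lemma} \label{regular}
Let $t_0\ne0$ be small, $h>0$, and let $\Gamma$ be meromorphic near $\{0\le\im\theta\le h+|\im t_0|\}\times\{t_0\}$. Then it is holomorphic there, and $\Psi$ continues up to height $h$ with values in $X\times\C^*$.
\end{lemma}

\paragraph{Proof of Lemma \ref{regular}.} Fix a generic $t$ near $t_0$. Since $u_\theta^3=[M_\theta,M_{\theta\theta}]$ is meromorphic, $u$ continues along all paths that avoid a discrete set. Its values stay in $X$, for otherwise $M=\gamma(u)$ would continue $\gamma$ across $\partial X$.

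At an exceptional point, $u_\theta$ behaves like a power. As $\im u$ is bounded on all sheets, $u$ has a finite limit and covers a punctured neighborhood of it. So the limit lies in $X$. Since $\gamma$ is a local embedding, $u$ is holomorphic at this point. The bound on $\im u$ extends the conclusion from generic $t$ to all $t$ near $t_0$.

Now $M$ is holomorphic, so by (\ref{Gamma}) a pole of $\Gamma$ propagates under $\theta\mapsto\theta\pm2t$. For non-real $t$ it would reach a neighborhood of the real axis, where there are none. Thus $\Gamma$ and $\lambda$ are holomorphic, and $\lambda\ne0$ by (\ref{area}).
\proofend

The next lemma is the main step. It says that, at almost every point of the edge, one reflection does not narrow a wedge of holomorphy. For real $b$, put
$$
W_b=\{(z,t)\in\C^2:\ \eta>0,\ \im z>b\eta\}.
$$

\begin{lemma} \label{step}
Near a point of $\R^2$, let $(u_0,\lambda_0)$ and $(u_1,\lambda_1)$ be holomorphic maps to $X\times\C^*$, defined on $W_0$ and on some $W_\beta$, $\beta>0$, respectively. Suppose that the Jacobian of $P=\gamma(u_0)+\lambda_0\gamma'(u_0)$ is bounded away from zero, and that $P=\gamma(u_1)-\lambda_1\gamma'(u_1)$. Then, for almost every nearby $e\in\R^2$ and every $\eps>0$, the map $(u_1,\lambda_1)$ continues to $W_\eps$ near $e$, with values in $X\times\C^*$.
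\end{lemma}

\paragraph{Proof of Lemma \ref{step}.} It suffices to continue $u_1$ with values in $X$: then $P$ determines $\lambda_1$, and the Jacobian shows that $\lambda_1\neq0$. Fix $\eps$. For $e=(x,\xi)$ and $r=2^{-n}$, let $b_n(e)$ be the least $b\ge0$ such that $u_1$ continues to
$$
W_b\cap\{|z-x|<(\beta+3)r,\ |t-\xi|<r\}.
$$
This sequence is non-increasing. Suppose that its limit exceeds $\eps$ on a set $E$ of positive measure in a small square. We shall show that the slope typically drops by $\const/n$ within $O(\log n)$ scales. This is impossible, since $\sum1/(n\log n)$ diverges.

\medskip\noindent{\it A lower bound for $\lambda$.} Let $(u_i,\lambda_i)$ be defined in a ball of radius $d$. In the concentric ball of half the radius, $|du_i|=O(1/d)$, so the Jacobian condition gives $|d(\lambda_i^2)|\ge\const\cdot d$. Follow the steepest descent of $|\lambda_i^2|$ from the center. Since it never reaches zero,
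\begin{equation} \label{low}
|\lambda_i|\ge\const\cdot d\quad\hbox{at the center}.
\end{equation}

\noindent{\it An energy bound.} Put $y=\im z$. We work in a fixed wide cone where $y$ and $\eta$ are comparable. Attach to the point $(z,t)$ the chart $A=A_s$ with $s=u_1(z+i\beta\eta,t)$. By the Schwarz lemma, the first and second derivatives of $A$, relative to $A$, are $O(\eta^{-1})$ and $O(\eta^{-2})$. Let $\psi=\log(1+|A^{-1}P|^2)$. For a unit vector $v$, let $\nu_v$ be the Fubini--Study length of the derivative of $A^{-1}P$ along $v$, with $A$ held fixed. The curvature formula for the line spanned by $(1,P)$ in a Hermitian bundle gives
$$
\partial_v\bar\partial_v\psi\ge\tfrac12\nu_v^2-O(\eta^{-2}).
$$

Average over $(\re z,\re t)$ with a smooth cutoff equal to 1 near our square, and denote the result by a bar. Harnack's inequality bounds $\delta(u_i)$ below by a power of $\eta$ at the points involved. So $\psi\le2\log^+|\lambda_0|+O(\log\frac1\eta)$. On each complex line $z=x+bt$ with $x,b$ real, $\log|\lambda_0|$ is harmonic, and it is bounded below by (\ref{low}). Poisson's formula then gives $\bar\psi=O(\log\frac1\eta)$.

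It follows that, for a large constant $c$, the function $F=\bar\psi+c\log\frac1{y\eta}$ is convex in $(y,\eta)$, with
$$
0\le F=O(\log\tfrac1\eta),\qquad \Delta F\ge\overline{\nu^2},\qquad\hbox{where }\nu^2=\nu_{\partial_z}^2+\nu_{\partial_t}^2.
$$
By convexity, the derivatives of $F$ along unit vectors of the cone are bounded above near the vertex. The integral of $\Delta F$ over the part $\eta\asymp r$ of a smaller cone is bounded by a multiple of the oscillation of $F$ on a larger such region. Hence it is bounded by a multiple of $F(2^{-j}r,2^{-j}r)-F(2^jr,2^jr)+O(r)$, with $j$ fixed. These differences telescope.

Let $\mathcal E_n(e)$ be $r^{-2}$ times the integral of $\nu^2$ over the set where $y,\eta\asymp r$ and the real parts are within $O(r)$ of $e$. The constants are chosen large, depending on $\eps$ and $\beta$. We have proved that
$$
\sum_{n\le N}\int_E\mathcal E_n=O(N).
$$
So, for a large $K$, the sets $E_n=\{e\in E:\mathcal E_n(e)\le K\}$ satisfy $\sum_{n\le N}|E_n|\ge N|E|/2$ for all large $N$. Therefore
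\begin{equation} \label{div}
\sum_n\frac{|E_n|}{n\log n}=\infty.
\end{equation}

\noindent{\it Crossing the face of the wedge.} For $e\in E_n$, use the coordinates
$$
\zeta=\frac{z-x-b_n(e)(t-\xi)}r,\qquad\tau=\frac{t-\xi}r.
$$
Then $u_1$ is defined for $|\zeta|<2$, $|\tau|<1$, $\im\zeta>0$, $\im\tau>0$. We claim that there is $\rho>0$ with the following property for all large $n$ and all $e\in E_n$. In some bidisc of radius $\rho$, centered near $(0,i/2)$ on the face $\im\zeta=0$, the function $u_1$ continues as an at most two-valued function with values in $X$, and it has at most $n/\rho$ branch points on each line $\tau=\const$.

It is enough to prove this along a subsequence of an arbitrary sequence of pairs $(n,e)$ with $n\to\infty$. Normalize $\gamma$, $u_1$ and $P$ by the chart attached to $(0,i/2)$. We may assume that the curves tend to a limit curve $\gamma_*$, defined on $X_*$. By the Schwarz lemma, we may assume that $u_1$ tends, for $\im\zeta>0$, to a map $u_*$ with values in $X_*$.

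The normalized maps $P$ have bounded Fubini--Study energy near $(0,i/2)$. So the forms $dd^c\log(1+|P|^2)$ have local potentials bounded in $L^1$. Consequently, suitable holomorphic multiples of $(1,P)$ subconverge to a non-zero limit. Choose a ball centered on the face and free of zeros of this limit. There $P$ converges to a holomorphic map $P_*$ to $\CP^2$, and $P_*$ lies on the tangent line of $\gamma_*$ at $u_*$.

Suppose first that $u_*$ has a cluster value $s\in X_*$ at a point $o$ of the face in this ball. Consider the equation saying that $P_*(o)$ lies on the tangent line at a variable parameter. Its root $s$ is simple, or double if $P_*(o)=\gamma_*(s)$. Thus, for large $n$, the equation for $P$ has one or two roots near $s$ throughout a fixed neighborhood of $o$. By connectedness, the normalized $u_1$ is one of them.

If there are two roots, the square of their difference is a bounded holomorphic function. For $\im\zeta>0$ it is comparable to the square of the normalized $\lambda_1$. By (\ref{low}), it is at least $\const\cdot4^{-n}$ in modulus at a fixed distance from the face. Jensen's formula gives $O(n)$ zeros on each line, as claimed.

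It remains to exclude the possibility that $u_*$ leaves every compact subset of $X_*$ at all points of the face in the ball. Map $X_*$ conformally onto a disc. By Schwarz reflection, $u_*$ then continues across the face and is a non-constant function of $\zeta$ alone. Fix $\tau$ and take $s=u_*$ as the parameter near a generic point. We obtain a holomorphic curve $\Sigma(s)$ in $\CP^2$, defined across an arc of $\partial X_*$, that lies on the tangent line at $s$ for $s\in X_*$.

If $\Sigma$ lies at infinity, the slope of $\gamma_*'$ continues across the arc, and so does the affine curvature at generic points. This contradicts Lemma \ref{quiet}. Otherwise, by Hurwitz's theorem, $\Sigma=\gamma_*-\mu\gamma_*'$ with $\mu$ holomorphic. By Lemma \ref{quiet} again, $\mu\not\equiv0$. So $|\mu(s_m)|$ is bounded away from zero along some sequence $s_m$ tending to a point of the arc.

Normalize once more, at the points $s_m$. Near their limit, $\Sigma$ meets every line not containing it a bounded number of times. By Crofton's formula, the normalized curves $\Sigma$ have bounded area, so they subconverge in $\C$ off a discrete set to a holomorphic curve. The normalized functions $\mu$ are holomorphic and tend to infinity at the origin. By the maximum principle, the limit of the curves $\Sigma$ lies at infinity. This was just seen to be impossible, and the claim follows.

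\medskip\noindent{\it The drop of the slope.} Put $d=\rho^2/(100n)$. For each $\tau$ in the bidisc, at least half of the points $w$ of the real $\zeta$-diameter are centers of $4d$-discs in the bidisc without branch points. By Fubini's theorem, for a definite proportion of the points $w$, this holds on a set of $\tau$ of definite area.

Fix such a $w$. Apply Lemma \ref{hartogs} to $u_1$, composed with a conformal map of $X$ onto the unit disc, with centers $w'+id$, where $w'$ is real and $|w'-w|<d$. The radius is at least $d$ on the whole unit half-disc in $\tau$, and at least $2d$ on the set just described. A non-negative superharmonic function that is at least $\log2$ on this set is at least $c_1\im\tau$ for $|\tau|<1/2$, with $c_1>0$ independent of $n$. So $u_1$ continues to
$$
|\re\zeta-w|<d,\qquad \im\zeta>-c_1d\,\im\tau,\qquad|\tau|<1/2.
$$

Let $n'=n+\lceil2\log_2n\rceil$. We have found a set of points $e'$ near $e$, of measure at least $c_2r^2$, such that
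$$
b_{n'}(e')+c_2/n\le b_n(e)\le b_{n-1}(e').
$$
Here $c_2>0$ does not depend on $n$ or $e$. By a covering argument,
$$
\int(b_{n-1}-b_{n'})\ge\const\cdot|E_n|/n.
$$
On the other hand, each difference $b_m-b_{m+1}$ occurs in $b_{n-1}-b_{n'}$ for $O(\log m)$ values of $n$, all comparable to $m$. So $\sum(b_{n-1}-b_{n'})/\log n$ is uniformly bounded. This contradicts (\ref{div}).
\proofend

We can now finish the proof of Theorem \ref{main}. For small $t$, let $a(t)$ be the supremum of heights $h$ such that $\Gamma$ is holomorphic near $\{0\le\im\theta\le h\}\times\{t\}$. This function is superharmonic by Hartogs' theorem, and it exceeds some $a_0>0$. By Lemma \ref{regular}, $\Psi$ takes values in $X\times\C^*$ up to height $a(t)-|\eta|$. The mean of $\im u$ over a horizontal circle is its height, so $a(t)\le H+|\eta|$.

Take a small disc centered on the positive axis. Let $\tilde a$ be harmonic in each of its two halves, equal to $a$ on the real diameter and to $a_0$ on the circle. Then $\tilde a\le a$, so $\tilde a$ is superharmonic, with Riesz measure on the diameter. At almost every real $t_0$, the maximal function and the maximal Hilbert transform of the nearby part of this measure are finite \cite{St}. Splitting the logarithmic potential at distance $2|t-t_0|$ from $t_0$, we get
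\begin{equation} \label{lip}
\tilde a(t)\ge a(t_0)-K(t_0)|t-t_0|
\end{equation}
for all complex $t$ near $t_0$, with $K(t_0)<\infty$.

In the upper half-disc write $\tilde a=\im g$, with $g$ holomorphic, and put $z=g(t)-\theta$. For a real point $(x,\xi)$, let $b(x,\xi)$ be the infimum of slopes $b$ such that $\Psi$ continues to $W_b$ near this point, with values in $X\times\C^*$. Then $b\le1$. The corresponding infimum for $\Psi\sigma$ is $b(x-2\xi,\xi)+2$. Apply Lemma \ref{step} to $\Psi$ and $\Psi\sigma$, after shears $z\mapsto z-ct$ with rational $c$; the Jacobian condition follows from (\ref{area}). We obtain
$$
b(x-2\xi,\xi)+2\le b(x,\xi)
$$
almost everywhere. By iteration, $b=-\infty$ almost everywhere.

Choose such a point $(x,t_0)$ so that $t_0/\pi$ is irrational, (\ref{lip}) holds, and $g$ has a non-tangential limit $g(t_0)$ with imaginary part $a(t_0)$. Take $N$ large compared with $K(t_0)+1$, then a small $\rho$, and then $r\ll\rho/N$. For $|t-t_0|\le r$, the map $\Psi$ is holomorphic in the disc of radius $\rho-(K(t_0)+1)r$ about $g(t_0)-x-i\rho$. On the arc $|t-t_0|=r$, $\eta\ge r/2$, the radius can be increased by $Nr/2$, because $b(x,t_0)<-N$. By Lemma \ref{hartogs}, the radius at $t_0$ exceeds $\rho$.

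So $\Gamma$ continues along a vertical segment that reaches above $a(t_0)$. By Lemmas \ref{column} and \ref{regular}, it is holomorphic on a whole cylinder of that height. This contradicts the definition of $a(t_0)$ and proves the theorem.
\proofend

\paragraph{\bf Remarks.}
1). For smooth integrals, Theorem \ref{main} leaves one possibility open: $k$ has a natural boundary and is bounded by a power of $1/\delta$, but $\delta^2k$ is unbounded. We could not exclude it. The bound on $\delta^2k$ is used to make the charts $A_s$ vary slowly, and to obtain Lemma \ref{quiet} at every scale.

2). The conjecture is also made for merely continuous foliations by invariant curves, which we have not treated. Smoothness of the integral is used only in Lemma \ref{conj}. For inner billiards, the analog of that lemma for continuous foliations is given in \cite{O1}.

\begin{thebibliography}{99}

\bibitem{Bi} M. Bialy. {\it Integrable outer billiards and rigidity.} J. Mod. Dyn. {\bf 20} (2024); arXiv:2306.12494.

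\bibitem{BG} X. Buff, N. Goncharuk. {\it Complex rotation numbers.} J. Mod. Dyn. {\bf 9} (2015).

\bibitem{Gl} A. Glutsyuk. {\it On rationally integrable planar dual and projective billiards.} arXiv:2112.07056.

\bibitem{GS} A. Glutsyuk, E. Shustin. {\it On polynomially integrable planar outer billiards and curves with symmetry property.} Math. Ann. {\bf 372} (2018); arXiv:1607.07593.

\bibitem{Ka} Th. Kaluza. {\it \"Uber die Koeffizienten reziproker Potenzreihen.} Math. Z. {\bf 28} (1928).

\bibitem{LM} C. LeBrun, L. Mason. {\it Zoll manifolds and complex surfaces.} J. Differential Geom. {\bf 61} (2002).

\bibitem{O1} OpenAI. {\it Continuous phase foliations create analytic caustic collars.} Preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI. {\it Rigidity of smooth billiards with a continuous caustic collar.} Preprint, 2026, github.com/openai/math.

\bibitem{Ra} T. Ransford. {\it Potential theory in the complex plane.} Cambridge Univ. Press, 1995.

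\bibitem{Siu} Y.-T. Siu. {\it Techniques of extension of analytic objects.} Marcel Dekker, 1974.

\bibitem{St} E. Stein. {\it Singular integrals and differentiability properties of functions.} Princeton Univ. Press, 1970.

\bibitem{Ta} S. Tabachnikov. {\it On algebraically integrable outer billiards.} Pacific J. Math. {\bf 235} (2008); arXiv:0708.0255.

\end{thebibliography}
\end{document}
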